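\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\RR}{\mathrm R}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1. #2.}}

\title[First critical velocity in 3D Gross--Pitaevskii]{First critical velocity in the three-dimensional Gross--Pitaevskii model: the Lundh--Pethick--Smith formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Gross--Pitaevskii energy in $\R^3$ of a rotating condensate in an axisymmetric harmonic trap, in the Thomas--Fermi limit $\ep\to0$. Below a critical velocity the minimizer is exactly the non-rotating ground state, and above it vortices are present. For every trap we determine this velocity up to $O(\log|\log\ep|)$ in terms of a weighted isoflux problem. If the ratio of the axial to the radial trap frequency exceeds $1/\sqrt2$, as it does for spherical and oblate traps, we determine it up to $o(1)$. This proves the formula predicted by Lundh, Pethick, and Smith in 1997. If the ratio is at most $1/2$, that formula fails at leading order and the first minimizers with vortices break the rotational symmetry.
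\end{abstract}
\maketitle

\section{Introduction}

\subsection{The problem and earlier work}
A trapped Bose--Einstein condensate does not respond to a slow rotation about its symmetry axis. Past a critical angular velocity, its ground state acquires quantized vortex lines. Computing this velocity is one of the basic questions in the theory of trapped gases \cite{DGPS,Fet}.

We write $x=(x_1,x_2,z)$, with cylindrical coordinates $(r,\theta,z)$, and set
\[
V=r^2+\beta^2z^2,\qquad \rho=(1-V)_+,\qquad D=\{V<1\},\qquad M=\int_{\R^3}\rho=\frac{8\pi}{15\beta}.
\]
Here $\beta>0$ is the ratio of the axial to the radial trap frequency, and $\rho$ is the Thomas--Fermi density. At angular velocity $\Omega\in[0,1/\ep)$, the condensate minimizes $E_\ep(u)-\Omega\mathcal L(u)$, where
\[
E_\ep(u)=\int_{\R^3}\frac12|\nabla u|^2+\frac{V}{2\ep^2}|u|^2+\frac1{4\ep^2}|u|^4,\qquad
\mathcal L(u)=\int_{\R^3}(iu,\partial_\theta u),
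\]
over $\mathcal H=\{u\in H^1(\R^3,\mathbb C): |x|u\in L^2,\ \int|u|^2=M\}$. The bracket $(\cdot,\cdot)$ is the real scalar product in $\mathbb C$. The unit of length is the radius $R_\perp$ of the cloud, the unit of $\Omega$ is $\hbar/(mR_\perp^2)$, and $\ep=\xi/R_\perp$, with $\xi$ the healing length at the center. Minimizers exist and are smooth. For $\Omega=0$ the minimizer is unique up to a constant phase \cite{LSY}, and we call $\eta_\ep$ the positive one. The first critical velocity is
\begin{equation}\label{defOm}
\Omega_\ep=\inf\left\{\frac{E_\ep(u)-E_\ep(\eta_\ep)}{\mathcal L(u)}:\ u\in\mathcal H,\ \mathcal L(u)>0\right\}.
\end{equation}

Lundh, Pethick, and Smith \cite{LPS} computed the energy of a straight vortex on the axis and predicted that, in physical units, the critical velocity is
\begin{equation}\label{LPS}
\frac{5\hbar}{2mR_\perp^2}\,\log\frac{0.671\,R_\perp}{\xi}.
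\end{equation}
This has become the standard formula for the transition; see \cite{DGPS,Fet}. Their computation tests \eqref{defOm} with one configuration, so it can only yield an upper bound.

In two dimensions the transition is well understood. Following Serfaty \cite{Ser}, Ignat and Millot \cite{IM1,IM2} found the critical velocity for vortices in the bulk of a harmonic trap. Pitaevskii asked whether vortices could appear earlier in the region of low density. Aftalion, Jerrard, and Royo-Letelier \cite{AJR} answered this for radial traps in the plane: up to $O(\log|\log\ep|)$ from the threshold, the minimizer equals the non-rotating ground state.

Much less is known in three dimensions; see \cite[Chapters 6 and 8]{Aft} for an account and for open problems. Aftalion and Rivi\`ere \cite{AR} formally derived an energy for a vortex line. Aftalion and Jerrard \cite{AJ} showed that, for this line energy, the first vortex is straight if $\beta\ge1$ and bent if $\beta<\sqrt{2/13}$, and that the axis is locally stable if $\beta>1/\sqrt2$. Jerrard \cite{Jer07} and Montero \cite{Mon} justified the line energy by $\Gamma$-convergence, and Baldo, Jerrard, Orlandi, and Soner \cite{BJOS} obtained a limiting vortex density model. These works allow traps without symmetry. They locate the transition up to $o(|\log\ep|)$, in the sense that below it the vorticity tends weakly to zero. Such a statement does not exclude short vortex lines, or vortices near or outside $\partial D$, so it gives no lower bound for \eqref{defOm}. For superconductors, thresholds with smaller errors have been obtained through the \emph{isoflux problem} \cite{RSS}, and through its weighted version in the presence of pinning \cite{Rom}. There the weight is bounded away from zero.

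In this work we determine $\Omega_\ep$ for the three-dimensional problem in the whole space. We prove \eqref{LPS}, including the constant, for a range of traps that contains all spherical and oblate ones, and we answer Pitaevskii's question for every $\beta$.

\subsection{Main results}
Throughout, $L=|\log\ep|$. We say that a continuous map $u$ \emph{has a vortex} in an open set if the set contains a closed planar disc on whose boundary $u$ does not vanish and has nonzero winding number.

\begin{definition}[Weighted isoflux problem]
For a Lipschitz curve $\Gamma$ we let $|\Gamma|_\rho=\int_\Gamma\rho\,ds$, and we set
\[
\RR=\sup_\Gamma\frac{1}{|\Gamma|_\rho}\int_\Gamma\rho^2\,dz,
\]
where $\Gamma$ ranges over the Lipschitz curves in $\R^3$ with endpoints outside $D$ and $|\Gamma|_\rho>0$.
\end{definition}

The axis has ratio $4/5$, so $4/5\le\RR\le1$. Our first result holds for every trap.

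\begin{theorem}\label{thm1}
Let $\beta>0$. There exist $\ep_0,K>0$ such that, for $\ep<\ep_0$,
\begin{equation}\label{main1}
\frac{2L}{\RR}-K\log L\le\Omega_\ep\le\frac{2L}{\RR}+K .
\end{equation}
If $0\le\Omega<\Omega_\ep$, the minimizers of $E_\ep-\Omega\mathcal L$ in $\mathcal H$ are exactly the functions $e^{i\alpha}\eta_\ep$, $\alpha\in\R$. If $\Omega_\ep<\Omega\le L^2$, every minimizer has a vortex in $D$.
\end{theorem}

To state the second result, let $f_0(r)e^{i\theta}$ be the degree-one radial solution of $-\Delta u=u(1-|u|^2)$ in $\R^2$, and let $e_\ep(v)=\frac12|\nabla v|^2+\frac1{4\ep^2}(1-|v|^2)^2$. The profile $f_0$ is increasing and $1-f_0(r)=O(r^{-2})$. The core constant of Bethuel, Brezis, and H\'elein \cite{BBH} is given by
\begin{equation}\label{gamma}
\gamma=\lim_{S\to\infty}\Big(\int_{B_S}e_1(f_0e^{i\theta})-\pi\log S\Big);
\end{equation}
see \cite[Proposition 3.11]{SS}. We put $\Lambda_0=\frac\gamma\pi+2\log2-\frac{13}6$.

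\begin{theorem}\label{thm2}
If $\beta>1/\sqrt2$, then
\[
\Omega_\ep=\frac52\,(L+\Lambda_0)+o(1)\qquad\text{as }\ep\to0 .
\]
\end{theorem}

The known numerical value $e^{\gamma/\pi}\approx1.464$ gives $e^{\Lambda_0}\approx0.671$, so this is \eqref{LPS}. Some restriction on $\beta$ is necessary.

\begin{theorem}\label{thm3}
If $\beta\le1/2$, then $\RR>4/5$, and hence $\lim\Omega_\ep/L<5/2$. Moreover, given $\tau>0$, if $\ep$ is small and $\Omega_\ep<\Omega\le(\frac52-\tau)L$, then no minimizer has the form $f(r,z)e^{in\theta}$.
\end{theorem}

For $1/2<\beta\le1/\sqrt2$ we prove \eqref{main1}, but we do not decide whether \eqref{LPS} holds.

Let us comment on the proofs. A lower bound for \eqref{defOm} is an inequality between energy and angular momentum for \emph{all} configurations, so no additive error is allowed. The horizontal slices of $D$ have different planar critical velocities, and slicing along them loses a constant factor. For Theorem~\ref{thm2} we slice instead along the half-ellipsoids $z=\zeta\sqrt{1-r^2}$, which all have the same critical velocity at leading order. The remaining differences are of order one, and they average out because the vorticity is divergence-free. For the upper bound in \eqref{main1} we follow \cite{Rom} in testing with a vortex on a nearly optimal curve of the weighted isoflux problem. Our construction needs no hypothesis on the regularity or the length of such curves.

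\subsection*{Plan of the paper}
Section~\ref{sec:prelim} contains bounds on $\eta_\ep$, the energy splitting, and Jacobian estimates. The upper bounds for $\Omega_\ep$ are obtained in Section~\ref{sec:upper}, and Theorem~\ref{thm1} is proved in Section~\ref{sec:lower}. Section~\ref{sec:planar} gives a planar inequality with the sharp constant, from which we deduce Theorem~\ref{thm2} in Section~\ref{sec:sharp}. Theorem~\ref{thm3} is proved in Section~\ref{sec:cigar}.

\section{Some preliminaries}\label{sec:prelim}

We write $\eta=\eta_\ep$ and $\delta=L^{-3}$, and we always take $\ep$ small. The constants $c,C>0$ depend only on $\beta$ and on parameters that have been explicitly fixed. We let $jv=(iv,\nabla v)$ and $Jv=\frac12\curl jv$, so that $|Jv|\le\frac12|\nabla v|^2$. In the plane $Jv=\det\nabla v$. In space $Jv$ is a divergence-free vector field, whose vertical component we call $J_3v$.

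\subsection{Bounds on $\eta$}
The function $\eta$ is smooth and axisymmetric, decays exponentially together with its derivatives, and solves
\begin{equation}\label{eqeta}
-\ep^2\Delta\eta+(V+\eta^2)\eta=\mu\eta
\end{equation}
for some $\mu=\mu_\ep$. We define $\xi_\ep(r,z)=\int_r^\infty\eta^2(s,z)\,s\,ds$. The role of the quotient $\xi_\ep/\eta^2$ in the region of low density was identified in \cite{AJR}.

\begin{prop}\label{prop:eta}
We have
\begin{gather}
\|\eta^2-\rho\|_{L^\infty(\R^3)}+\|\eta^2-\rho\|_{L^1(\R^3)}+\int_\R\sup_{r\le1}|\eta^2-\rho|\,dz\le C\sqrt\ep,\label{TF}\\
\xi_\ep\le C(\rho+\delta)\,\eta^2\quad\text{in }\R^3.\label{tail}
\end{gather}
\end{prop}

\begin{proof}
\step{1}{Proof of \eqref{TF}}
On $\mathcal H$, the quantity $4\ep^2E_\ep(u)$ differs by a constant from
\[
\int2\ep^2|\nabla u|^2+(|u|^2-\rho)^2+2(V-1)_+|u|^2 .
\]
Testing with a multiple of $\sqrt{\rho+\ep}-\sqrt\ep$, we find $\|\eta^2-\rho\|_{L^2}\le C\sqrt\ep$. Since $\eta^2$ and $\rho$ have the same integral, the $L^1$ bound follows. Also $\mu M\le4\ep^2E_\ep(\eta)\le C$.

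Fix $x_0$, and let $s=\sqrt\ep$ and $B=B(x_0,s)$. Put $a=\sup_B(\mu-V)_+$. The function $h=4\ep s/(s^2-|x-x_0|^2)$ satisfies $\ep^2\Delta h\le h^3$. Hence $\sqrt a+h$ is a supersolution of $-\ep^2\Delta y=y(a-y^2)$ that blows up on $\partial B$, and $\eta(x_0)\le\sqrt a+4\sqrt\ep$.

Next let $\varphi$ be the first Dirichlet eigenfunction of $B$, with $\varphi(x_0)=\max\varphi=1$. At a minimum point of $\eta/\varphi$ we have $-\Delta\eta\le\pi^2s^{-2}\eta$, so $\eta^2\ge\mu-V-\pi^2\ep$ there. Therefore $\eta^2(x_0)\ge\inf_B(\mu-V)-\pi^2\ep$.

We conclude that $|\eta^2-(\mu-V)_+|\le C\sqrt\ep$ in $\R^3$. The $L^2$ bound then gives $|\mu-1|\le C\sqrt\ep$, and the $L^\infty$ bound follows. Finally, $\eta^2$ is subharmonic in $\{V>\mu\}$. The mean value inequality on unit balls bounds the part of the last integral in \eqref{TF} where $|z|\ge C$ by $C\int_{D^c}\eta^2\le C\sqrt\ep$.

\step{2}{Proof of \eqref{tail}}
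Choose a smooth function $p$ of $V$, constant outside $D$, such that
\[
\frac c{\rho+\delta}\le p\le\frac1{2(\rho+\delta)},\qquad |p'|\le C\delta^{-2},\qquad|p''|\le C\delta^{-3}.
\]
Then $p\eta^2\le1/2$ by \eqref{TF}. Harnack's inequality and interior estimates on balls of radius $\ep$ give $|\nabla\eta|\le C\eta/\ep$ in $\overline D$. Let $H=-\ep^2\Delta+V+3\eta^2-\mu$. In the half-space $\{x_1>0\}$ we have $H\partial_1\eta=-2x_1\eta$ and
\[
H(x_1p\eta)\le x_1\eta\,(2p\eta^2+C\ep\delta^{-3})-2\ep^2p\,\partial_1\eta .
\]
Put $h=x_1p\eta+\partial_1\eta$, which vanishes on $\{x_1=0\}$. Where $h>0$, the last term above is at most $2\ep^2p^2x_1\eta$, and so $Hh<0$. On the other hand, $H\ge2\eta^2$ as a quadratic form, because $\eta$ is a positive solution of \eqref{eqeta}. Testing with $h_+$ gives $h\le0$, that is, $-\partial_r\eta\ge rp\eta$. Since $\rho$ is nonincreasing in $r$,
\[
\xi_\ep(r,z)\le C\int_r^\infty(\rho+\delta)(-\partial_s\eta^2)\,ds\le C\big((\rho+\delta)\eta^2\big)(r,z).\qedhere
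\]
\end{proof}

\subsection{Energy splitting}
For $u=\eta v\in\mathcal H$, the identity of Lassoued and Mironescu \cite{LM} reads $E_\ep(u)=E_\ep(\eta)+F(v)$, and we have $\mathcal L(u)=P(v)$, where
\[
F(v)=\int_{\R^3}\frac{\eta^2}2|\nabla v|^2+\frac{\eta^4}{4\ep^2}(1-|v|^2)^2,\qquad P(v)=\int_{\R^3}\eta^2(iv,\partial_\theta v).
\]
It follows from \eqref{eqeta} by integration by parts when $u\in C_c^\infty$, and in general by density.

We will compare $F$ and $P$ with explicit functionals. Let $D_+=\{V<1+\delta/2\}$ and $\bar\rho=\rho+\delta/4$, and set
\begin{gather*}
g(v)=\frac{\bar\rho}2|\nabla v|^2+\frac{\bar\rho^2}{4\ep^2}(1-|v|^2)^2,\qquad G(v)=\int_{D_+}g(v),\\
Q(v)=\int_D\rho\,(iv,\partial_\theta v)=\frac12\int_D\rho^2J_3v .
\end{gather*}

\begin{prop}\label{prop:red}
\emph{(i)} Let $v$ be Lipschitz, with $|v|\le1$, $P(v)\ge c$, and $\int\eta^2(1-|v|^2)\le\ep^{3/2}$. Then $\Omega_\ep\le F(v)/P(v)+C\ep$.

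\emph{(ii)} Let $\eta v\in\mathcal H$, $\lambda=\sqrt{1-\delta}$, and $\tilde v(x)=v(\lambda x)$. Then
\begin{equation}\label{red}
\lambda^7G(\tilde v)\le F(v),\qquad |P(v)-\lambda^5Q(\tilde v)|\le C\delta F(v).
\end{equation}
Consequently, if $1\le\Lambda\le CL$ and $\Lambda Q(v)\le G(v)$ for all $v\in C^\infty(\R^3,\mathbb C)$, then $\Omega_\ep\ge\Lambda-C/L$.
\end{prop}

\begin{proof}
(i) We have $\kappa\eta v\in\mathcal H$ for some $\kappa$ with $1\le\kappa^2\le1+C\ep^{3/2}$. Since
\[
(1-\kappa^2|v|^2)^2\le(1-|v|^2)^2+(\kappa^2-1)^2,
\]
we get $F(\kappa v)\le\kappa^2F(v)+C\ep$, while $P(\kappa v)=\kappa^2P(v)$.

(ii) By \eqref{TF}, $\eta^2(\lambda x)\ge\lambda^2\bar\rho(x)$ in $D_+$, which gives the first inequality. For the second we may assume $v\in C_c^\infty$, by density. Let $\rho_\delta=(\rho-\delta)_+$, so that $\rho_\delta(\lambda x)=\lambda^2\rho(x)$. Since $\curl(\xi_\ep\mathbf e_z)=\eta^2r\,\mathbf e_\theta$,
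\[
P(v)-\lambda^5Q(\tilde v)=2\int\Big(\xi_\ep-\frac{\rho_\delta^2}4\Big)J_3v .
\]
It suffices to check that $|\xi_\ep-\rho_\delta^2/4|\le C\delta\eta^2$. Where $\rho\le\delta$, this is \eqref{tail}. Where $\rho>\delta$, we use $0\le\rho^2-\rho_\delta^2\le2\delta\rho$ and $|\xi_\ep-\rho^2/4|\le C\sqrt\ep$. The latter follows from \eqref{TF}, and from \eqref{tail} at $r=1$.

Finally, the inequality $\Lambda Q\le G$ extends to $H^1(D_+)$ by density. With \eqref{red} it yields $P\le(\Lambda^{-1}+C\delta)F$.
\end{proof}

\subsection{Vortex balls and Jacobian estimates}
We need the ball construction of Jerrard \cite{Jer99} and Sandier \cite{San} in a form in which every error is proportional to the energy.

\begin{prop}\label{prop:balls}
Fix $k,A\ge1$. Let $U\subset\R^2$ be an open disc of radius at most $A$, and let $U'=\{y\in U:\dist(y,\partial U)\ge L^{-k}\}$. Let $v\in C^\infty(\overline U,\mathbb C)$ and $E=\int_Ue_\ep(v)$. There is a finite, possibly empty, family of disjoint closed discs $B_i\subset U$, with centers $a_i$, sum of radii at most $L^{-k}$, and degrees $d_i=\deg(v,\partial B_i)$, such that:
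\begin{enumerate}
\item[(a)] $\frac12\int_{B_i}|\nabla v|^2\ge\pi|d_i|(L-C\log L)$ for each $i$;
\item[(b)] for every Lipschitz function $\phi$ supported in $U'$,
\[
\Big|\int\phi\,Jv-\pi\sum d_i\phi(a_i)\Big|\le CL^{-k}\|\nabla\phi\|_\infty E;
\]
\item[(c)] if the family is nonempty, then $|v|\ge1-L^{-2}$ in $U'\setminus\bigcup B_i$.
\end{enumerate}
\end{prop}

\begin{proof}
If $E>L^{2k}$ we take the empty family. Then (b) holds because $|v|\le1+|1-|v|^2|$, so that
\[
\Big|\int\phi\,Jv\Big|\le\|\nabla\phi\|_\infty\int_U|v||\nabla v|\le C\|\nabla\phi\|_\infty(\sqrt E+\ep E).
\]

Assume $E\le L^{2k}$. We use two facts from \cite[Chapter 4]{SS}. First, for $0<t<1$, the points at distance more than $\ep$ from $\partial U$ where $||v|-1|\ge t$ can be covered by disjoint closed discs of total radius at most $C\ep E/t^2$. We take $t=L^{-2}$ and total radius $r_0=C\ep L^{2k+4}$. Second, these discs can be grown and merged into disjoint discs of any total radius $r_1\in(r_0,1)$ with the following property. On each final disc at distance more than $\ep$ from $\partial U$, the Dirichlet energy of $v/|v|$ outside the initial discs is at least $\pi|d|(\log(r_1/r_0)-C)$, where $d$ is its degree. We take $r_1=L^{-k}/4$ and keep the discs that meet $U'$. This gives (a) and (c).

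For (b), let $v_*=v/\max(|v|,\frac12)$. Then $|jv-jv_*|\le2|1-|v|^2||\nabla v|\le C\ep e_\ep(v)$. Moreover, $Jv_*$ vanishes in $U'\setminus\bigcup B_i$, satisfies $|Jv_*|\le C|\nabla v|^2$, and has integral $\pi d_i$ over $B_i$. It remains to replace $\phi$ by $\phi(a_i)$ on $B_i$.
\end{proof}

The next statement is a variant of the weighted Jacobian estimate of \cite{Jer07}.

\begin{prop}\label{prop:jac}
Let $Y$ be a vector field supported in $\{V\le1+\delta/4\}$, with Lipschitz constant at most $L^7$. For every smooth $v$,
\begin{equation}\label{jac}
\Big|\int Y\cdot Jv\Big|\le\frac1{L-C\log L}\int_{D_+}\frac{|Y|}{\bar\rho}\,g(v)+C\delta\,G(v).
\end{equation}
If $v$ has no vortex in $D_+$, the first term on the right can be omitted.
\end{prop}

\begin{proof}
Let $\ep'=2\ep/\sqrt\delta$. Then $|\log\ep'|=L-O(\log L)$ and $\bar\rho\,e_{\ep'}(v)\le g(v)$. In particular, $\delta^2\int_{D_+}e_{\ep'}(v)\le4\delta G(v)$.

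Let $\ell=L^{-13}$. Take a smooth partition of unity $\psi_n\ge0$, with $\psi_n$ supported in $B(x_n,\ell)$ and $|\nabla\psi_n|\le C/\ell$, such that the balls $B(x_n,2\ell)$ have bounded overlap. Put $Y_n=Y(x_n)$. Then $\sum\psi_n|Y-Y_n|\le\delta^2$, and this sum vanishes outside $D_+$. So we may replace $Y$ by $\sum\psi_nY_n$.

Suppose $Y_n\ne0$, so that $B(x_n,2\ell)\subset D_+$. On a plane $\Pi$ orthogonal to $Y_n$, the function $Y_n\cdot Jv$ is $|Y_n|$ times the planar Jacobian $J_\Pi v$. We apply Proposition~\ref{prop:balls} in $U=\Pi\cap B(x_n,2\ell)$, with parameter $\ep'$ and $k=30$. By (a) and (b),
\[
\Big|\int_\Pi\psi_nJ_\Pi v\Big|\le\frac1{L-C\log L}\int_\Pi\psi_ne_{\ep'}(v)+CL^{-17}\int_Ue_{\ep'}(v).
\]
If $v$ has no vortex, all degrees vanish and the first term is absent. We multiply by $|Y_n|\le CL^7$, integrate over the parallel planes, and sum over $n$.
\end{proof}

We also use the following lower bound; see \cite[Theorems 4.1 and 5.3]{AP}.

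\begin{prop}\label{prop:AP}
Let $\ep_n\to0$, $v_n\in H^1(B_1,\mathbb C)$, and $N\ge1$. Assume that $Jv_n\to\pi N\delta_0$ in the norm dual to that of the compactly supported Lipschitz functions in the unit disc $B_1$, where $\delta_0$ is the Dirac mass at the origin. Then
\[
\liminf_{n\to\infty}\Big(\int_{B_1}e_{\ep_n}(v_n)-\pi N|\log\ep_n|\Big)
\]
is not $-\infty$, and it is at least $\gamma$ if $N=1$.
\end{prop}

\section{Upper bounds for the critical velocity}\label{sec:upper}

\begin{prop}\label{prop:up1}
For every $\beta>0$ we have $\Omega_\ep\le2L/\RR+C$.
\end{prop}

\begin{proof}
\step{1}{Choice of a curve}
We claim that there is a Jordan curve $\Gamma\subset\{x_2=0\}\cap\{\rho\ge\delta\}$ such that
\begin{equation}\label{curve}
c\le|\Gamma|_\rho\le C,\qquad\int_\Gamma\rho^2\,dz\ge\Big(\RR-\frac CL\Big)|\Gamma|_\rho .
\end{equation}
Its Euclidean length is then at most $CL^3$.

Start from a curve with ratio larger than $\RR-1/L$. As in \cite{AJ}, mapping it to the plane by $x\mapsto(r,0,z)$ does not decrease the ratio. By approximation we may take it to be a polygon in general position. We discard its portions in $\{\rho\le\delta\}$, whose ratios are at most $\delta$, and we erase loops from what is left. This produces finitely many simple closed polygons, and simple arcs with endpoints on $\{\rho=\delta\}$. One of these pieces, say $\Gamma_0$, has ratio larger than $\RR-1/L$.

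In particular, $\rho>3/4$ somewhere on $\Gamma_0$. If $|\Gamma_0|_\rho$ were small, $\Gamma_0$ would stay in $\{\rho>1/2\}$. It would then be closed, and $\int_{\Gamma_0}\rho^2dz\le C|\Gamma_0|_\rho^2$ would contradict the bound on its ratio. Thus $|\Gamma_0|_\rho\ge c$.

If $\Gamma_0$ is an arc, we close it along the ellipse $\{\rho=\delta\}$, which changes both integrals by $O(\delta)$. We call the resulting curve $\Gamma$, and $\mathcal O$ the planar region that it encloses. By Green's formula,
\begin{equation}\label{green}
\int_\Gamma\rho^2dz=4\Big|\int_{\mathcal O}\rho\,x_1\,dx_1dz\Big|\le C,
\end{equation}
and \eqref{curve} follows.

\step{2}{Mass of tubular neighborhoods}
Let $\Theta(s)$ be the integral of $\eta^2$ over $\{\dist(\cdot,\Gamma)<s\}$. We claim that, for $s$ below a fixed small $s_0$,
\begin{equation}\label{tube}
\Theta(s)\le\pi s^2|\Gamma|_\rho+Cs^{13/6}+C\sqrt\ep L^3s^2 .
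\end{equation}
The $s$-neighborhood of an arc of length $l$ has volume at most $\pi s^2l+\frac43\pi s^3$. For polygons this follows by adding one segment at a time, and in general by approximation. By \eqref{TF}, we may therefore replace $\eta^2$ by $\rho$ at the price of the last term in \eqref{tube}.

Travel once along $\Gamma$ and select consecutive non-overlapping arcs of length $l=s^{5/6}$. Each one starts at the first remaining point where $\rho\ge s^{2/3}$, and the last one may be shorter. On the $s$-neighborhood of such an arc, $\rho$ is at most $1+Cs^{1/6}$ times its minimum on the arc. So the full arcs contribute at most $\pi s^2(1+Cs^{1/6})|\Gamma|_\rho$, and the last one at most $Cs^2l$. The rest of the neighborhood lies in $\{|x_2|<s,\ \rho(x_1,0,z)\le Cs^{2/3}\}$, where $\rho$ has integral at most $Cs^{7/3}$. This proves \eqref{tube}.

\step{3}{Energy of the test function}
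Let $d(x_1,z)$ be the signed distance to $\Gamma$ in the plane, positive in $\mathcal O$. We set
\[
\psi=d+ix_2,\qquad v=\frac{\psi}{\max(|\psi|,\ep)} .
\]
Then $|\psi|=\dist(\cdot,\Gamma)$. Since $|\nabla d|\le1$ and $\nabla d\perp\nabla x_2$, the phase $\varphi$ of $\psi$ satisfies $|\nabla\varphi|\le1/|\psi|$. Using \eqref{tube} and $\Theta\le M$, we obtain
\[
F(v)\le C\frac{\Theta(\ep)}{\ep^2}+\int_\ep^\infty\frac{d\Theta(s)}{2s^2}\le C+\int_\ep^\infty\frac{\Theta(s)}{s^3}\,ds\le\pi L|\Gamma|_\rho+C .
\]
Also $\int\eta^2(1-|v|^2)\le\Theta(\ep)\le C\ep^2$.

\step{4}{Angular momentum}
We have $(iv,\partial_\theta v)=|v|^2\partial_\theta\varphi$. Replacing $|v|^2$ by $1$ changes $P(v)$ by at most $C\int_{\{|\psi|<\ep\}}|\psi|^{-1}\le C\ep L^3$. On almost every circle about the axis, $\psi$ does not vanish, and it is real only at $\theta=0$ and $\theta=\pi$. Its winding number there is $\mathbf 1_{\mathcal O}(r,z)-\mathbf 1_{\mathcal O}(-r,z)$. Therefore
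\[
P(v)=2\pi\int_{\mathcal O}\rho\,x_1\,dx_1dz+O(\sqrt\ep).
\]
After conjugating $v$ if necessary, \eqref{green} gives $P(v)=\frac\pi2\int_\Gamma\rho^2dz+O(\sqrt\ep)$. We conclude by \eqref{curve} and Proposition~\ref{prop:red}(i).
\end{proof}

We next make the computation of \cite{LPS} rigorous. Let $\sigma(z)=(1-\beta^2z^2)_+$. We record that
\begin{equation}\label{integrals}
\pi\int\sigma=|D|=\frac52M,\qquad\frac{\int\sigma\log\sigma}{\int\sigma}=2\log2-\frac53 .
\end{equation}

\begin{prop}\label{prop:up2}
For every $\beta>0$ we have $\Omega_\ep\le\frac52(L+\Lambda_0)+o(1)$.
\end{prop}

\begin{proof}
Fix $S$ large and let $f_S=\min(1,f_0/f_0(S))$. By \eqref{gamma},
\[
\int_{B_S}e_1(f_Se^{i\theta})\le\pi\log S+\gamma+\omega_S,
\]
where $\omega_S\to0$ as $S\to\infty$. We take $v=f_S(r/s(z))e^{i\theta}$, with $s(z)=\ep/\sqrt{\sigma(z)+\delta}$.

The derivative $\partial_zv$ is $O(1/\delta)$ and is supported in $\{r\le Ss(z),\ |z|\le1/\beta\}$, so it contributes $o(1)$ to $F(v)$. On each horizontal unit disc, the integral of $e_\ep(v)$ is $O(L/\delta)$. By \eqref{TF} we may thus replace $\eta^2$ by $\rho$, with an error $o(1)$.

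In the core $\{r\le Ss\}$ we use $\rho\le\sigma$. The energy of the slice at height $z$ is then at most
\begin{multline*}
\sigma(\pi\log S+\gamma+\omega_S)+\pi\int_{Ss}^\infty(\sigma-r^2)_+\frac{dr}r\\
=\pi\sigma\Big(L+\frac12\log\big(\sigma(\sigma+\delta)\big)-\frac12+\frac{\gamma+\omega_S}\pi\Big)+O(\ep).
\end{multline*}
By \eqref{integrals}, $F(v)\le\frac52M(L+\Lambda_0+\omega_S/\pi)+o(1)$. Moreover, $P(v)=\int\eta^2|v|^2=M-O(\ep^2/\delta)$. We apply Proposition~\ref{prop:red}(i), and then let $S\to\infty$.
\end{proof}

\section{Lower bound for the critical velocity}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm1}]
The upper bound in \eqref{main1} is Proposition~\ref{prop:up1}.

\step{1}{A calibration}
We use the minimal action construction familiar from weak KAM theory. For $x\in\R^3$, let
\[
\chi(x)=\inf_\Gamma\int_\Gamma(\RR\rho\,ds-\rho^2dz),
\]
where $\Gamma$ ranges over the Lipschitz curves from a point outside $D$ to $x$. By the definition of $\RR$, we have $\chi=0$ outside $D$. Appending a segment gives
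\[
\chi(x')\le\chi(x)+\int_{[x,x']}(\RR\rho\,ds-\rho^2dz).
\]
Hence $\chi$ is finite and Lipschitz, and $|\rho^2\mathbf e_z+\nabla\chi|\le\RR\rho$ almost everywhere.

Let $Y$ be the mollification of $\rho^2\mathbf e_z+\nabla\chi$ at radius $\delta^2$. It satisfies the hypotheses of Proposition~\ref{prop:jac}, and $|Y|\le\RR\rho+C\delta^2\le\RR\bar\rho$. The gradient part of $Y$ is orthogonal to $Jv$, which is divergence-free. The mollification changes $\rho^2$ by $O(\delta^2)$. Therefore, for smooth $v$,
\begin{equation}\label{QY}
\Big|2Q(v)-\int Y\cdot Jv\Big|\le C\delta\,G(v).
\end{equation}

\step{2}{The lower bound}
By \eqref{QY} and \eqref{jac},
\[
2Q(v)\le\Big(\frac{\RR}{L-C\log L}+C\delta\Big)G(v).
\]
Proposition~\ref{prop:red}(ii) now gives the lower bound in \eqref{main1}.

\step{3}{The minimizers}
Let $0\le\Omega<\Omega_\ep$. If $\mathcal L(u)>0$, then $E_\ep(u)-\Omega\mathcal L(u)>E_\ep(\eta)$ by \eqref{defOm}. If $\mathcal L(u)\le0$, then $E_\ep(u)-\Omega\mathcal L(u)\ge E_\ep(u)\ge E_\ep(\eta)$, with equality only for $u=e^{i\alpha}\eta$.

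Let $\Omega_\ep<\Omega\le L^2$, and let $u=\eta v$ be a minimizer. By \eqref{defOm}, $F(v)<\Omega P(v)$. Suppose that $u$ has no vortex in $D$. Since $\lambda D_+\subset D$, the map $\tilde v$ has none in $D_+$. The last statement of Proposition~\ref{prop:jac}, together with \eqref{QY} and \eqref{red}, gives $P(v)\le C\delta F(v)$. Hence $F(v)<CL^{-1}F(v)$, a contradiction.
\end{proof}

\section{A planar inequality with the sharp constant}\label{sec:planar}

In this section $t=|y|$ for $y\in\R^2$, and radial functions are identified with functions of $t$. The argument that counts the vortices follows \cite{Ser,IM2}.

\begin{prop}\label{prop:planar}
Given $A\ge1$ and $\tau>0$, there is $\ep_0>0$ such that the following holds for $\ep<\ep_0$. Let $1\le T\le A$, and let $w,q,\phi:[0,T]\to[0,\infty)$ be $A$-Lipschitz functions, equal to $1$ at $0$, such that
\[
\min(w,q)\ge\frac{(T-t)^6}A,\qquad\phi\le w\Big(1-\frac{t^2}A\Big),\qquad\phi=0\ \text{ on }[T-L^{-A},T].
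\]
Set $W=\lim_{s\to0}\big(\int_s^Tw\,\frac{dt}t+\log s\big)$. Then every $v\in C^\infty(B_T,\mathbb C)$ satisfies
\begin{equation}\label{planar}
\Big(L+W+\frac\gamma\pi-\tau\Big)\int_{B_T}\phi\,Jv\le\int_{B_T}\frac w2|\nabla v|^2+\frac q{4\ep^2}(1-|v|^2)^2 .
\end{equation}
\end{prop}

\begin{proof}
Suppose that \eqref{planar} fails along a sequence $\ep\to0$, all the data being allowed to depend on $\ep$. Write $\Lambda=L+W+\gamma/\pi-\tau$, and note that $|W|\le C$. Let $\mathcal E(X)$ be the integral on the right of \eqref{planar} taken over a set $X$, and let $\mathcal E=\mathcal E(B_T)$.

\step{1}{Vortex balls}
In $U=B_{T-L^{-A}/2}$ we have $w,q\ge L^{-7A}$, so $\int_Ue_\ep(v)\le L^{7A}\mathcal E$. We apply Proposition~\ref{prop:balls} in $U$ with $k=30A$. By (b) and (a),
\begin{gather}
(1-L^{-10})\,\mathcal E<\pi\Lambda\sum d_i\phi(a_i),\label{p1}\\
\mathcal E(B_i)\ge\pi|d_i|\,w(a_i)(L-C\log L).\label{p2}
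\end{gather}
In particular, the family is nonempty and (c) applies.

Let $\ell=L^{-1/4}$. Let $I$ be the set of indices with $d_i>0$ and $|a_i|<\ell/2$, and put $N=\sum_{i\in I}d_i$. By \eqref{p2} and the hypothesis on $\phi$,
\begin{equation}\label{p3}
(1-L^{-10})\mathcal E(B_i)-\pi\Lambda d_i\phi(a_i)\ge
\begin{cases}
d_i\,(cL|a_i|^2-C\log L),&i\in I,\\
cL^{1/2}|d_i|\,w(a_i),&i\notin I.
\end{cases}
\end{equation}
Inserting this in \eqref{p1}, we get
\begin{equation}\label{p4}
\mathcal E\Big(B_T\setminus\bigcup B_i\Big)+L\sum_{i\in I}d_i|a_i|^2+L^{1/2}\sum_{i\notin I}|d_i|\,w(a_i)<CN\log L .
\end{equation}
The inequality is strict, so $N\ge1$.

\step{2}{The number of vortices is bounded}
Since $w\ge c$ in $B_{3/4}$, \eqref{p4} shows that the discs with $i\notin I$ and $|a_i|<3/4$ have total absolute degree at most $N/2$. So $v$ has degree at least $N/2$ on each circle $\partial B_t$, $\ell<t<1/2$, that avoids the discs. The excluded radii have measure at most $2L^{-k}$. By (c) and the Cauchy--Schwarz inequality, a circle that avoids the discs and has degree $n$ satisfies
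\begin{equation}\label{circle}
\frac12\int_{\partial B_t}|\nabla v|^2\ge(1-L^{-2})^2\,\frac{\pi n^2}t .
\end{equation}
Thus the first term in \eqref{p4} is at least $cN^2\log L$, and $N\le C$. Along a subsequence, $N$ is constant.

Now \eqref{p4} gives $|a_i|=o(\ell)$ for $i\in I$, and $\sum_{i\notin I}|d_i|w(a_i)\to0$. By \eqref{p1}, $\mathcal E\le CL$. Fix a small $s>0$. For small $\ep$, the discs with $i\notin I$ and $d_i\neq0$ lie outside $B_{T-s}$. By \eqref{p3}, they can be dropped from both sides of \eqref{p1}. Using $\phi\le w$ and $w(a_i)\to1$ for $i\in I$, we arrive at
\begin{equation}\label{p5}
\mathcal E(B_{T-s})\le\pi L\sum_{i\in I}d_iw(a_i)+N(\pi W+\gamma-\pi\tau)+o(1).
\end{equation}

\step{3}{Energy outside $B_\ell$}
The circles with $\ell<t<T-s$ that avoid the discs have degree $N$. By \eqref{circle},
\begin{equation}\label{p6}
\mathcal E(B_{T-s}\setminus B_\ell)\ge\pi N^2\big(|\log\ell|+W\big)-Cs-o(1).
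\end{equation}

\step{4}{Energy inside $B_\ell$}
By (b) and Step 2, the Jacobians of the maps $v(\ell\,\cdot)$ converge to $\pi N\delta_0$ in the sense of Proposition~\ref{prop:AP}. That proposition, with parameter $\ep/\ell$, gives
\[
\int_{B_\ell}e_\ep(v)\ge\pi N(L-|\log\ell|)+\gamma_N-o(1),
\]
where $\gamma_N$ is a finite constant and $\gamma_1=\gamma$. In $B_\ell$ we have $w,q\ge\omega:=1-A\ell$, and so
\[
\mathcal E(B_\ell)\ge\omega\int_{B_\ell}e_\ep(v)+\sum_{i\in I}\frac12\int_{B_i}(w-\omega)|\nabla v|^2 .
\]
We have $0\le w-\omega\le2A\ell$ in $B_\ell$, and $\ell\log L\to0$. Hence, by (a), the sum is at least $\pi L\sum_{i\in I}d_i(w(a_i)-\omega)-o(1)$. The terms containing $\omega L$ cancel, and we obtain
\begin{equation}\label{p7}
\mathcal E(B_\ell)\ge\pi L\sum_{i\in I}d_iw(a_i)-\pi N|\log\ell|+\gamma_N-o(1).
\end{equation}

\step{5}{Conclusion}
Combining \eqref{p5}, \eqref{p6}, and \eqref{p7}, we find
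\[
\pi(N^2-N)\big(|\log\ell|+W\big)+\gamma_N-N\gamma+\pi N\tau\le Cs+o(1).
\]
This forces $N=1$, and then $\pi\tau\le Cs$. Since $s$ is arbitrary, we have a contradiction.
\end{proof}

\section{The sharp lower bound}\label{sec:sharp}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The upper bound is Proposition~\ref{prop:up2}. For the lower bound, we fix $\tau>0$ and $v\in C^\infty(\R^3,\mathbb C)$, and we estimate $Q(v)$ by $G(v)$. All errors below are uniform in $v$.

\step{1}{Slicing by half-ellipsoids}
Let $m=\sqrt{1-r^2}$. We parametrize $D$ by
\[
x=(y,\zeta m),\qquad y\in\R^2,\quad r=|y|<1,\quad|\zeta|<1/\beta .
\]
In these coordinates, $dx=m\,dy\,d\zeta$ and $\rho=\sigma m^2$, where $\sigma=\sigma(\zeta)$. Let $v_\zeta(y)=v(y,\zeta m)$. Since $\int_r^1(1-s^2)^{3/2}s\,ds=m^5/5$, an integration by parts in $y$ gives
\begin{equation}\label{Qslices}
\frac52\,Q(v)=\int\sigma\,\mathcal J(\zeta)\,d\zeta,\qquad\mathcal J(\zeta):=\int_{B_1}m^5Jv_\zeta\,dy .
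\end{equation}

Put $h=\sqrt{1+\zeta^2r^2/m^2}$. Keeping only the derivatives tangent to the leaf, we have
\[
|\nabla v|^2\ge h^{-2}|\partial_rv_\zeta|^2+r^{-2}|\partial_\theta v_\zeta|^2 .
\]
Let $\ep_\zeta=\ep/\sqrt{\sigma+\delta/4}$ and $\vartheta=L^{-1/2}$. Since $\bar\rho\ge m^2(\sigma+\delta/4)$,
\begin{equation}\label{Gslices}
\int_D(1-\vartheta r^2)\,g(v)\ge\int\sigma\,\mathcal E_\zeta\,d\zeta,
\end{equation}
where
\[
\mathcal E_\zeta=\int_{B_1}(1-\vartheta r^2)\Big[\frac{m^3}2\Big(\frac{|\partial_rv_\zeta|^2}{h^2}+\frac{|\partial_\theta v_\zeta|^2}{r^2}\Big)+\frac{m^5}{4\ep_\zeta^2}(1-|v_\zeta|^2)^2\Big]dy .
\]

\step{2}{The inequality on one leaf}
We pass to the conformal radius
\[
t=r\exp\int_0^r\frac{h(s)-1}s\,ds,\qquad\text{so that}\quad\frac{dt}t=h\,\frac{dr}r .
\]
Let $T$ be its value at $r=1$. Uniformly in $\zeta$, we have $r\le t\le Cr$, $dt/dr\ge1$, and $T-t\le Cm$. In the polar coordinates $(t,\theta)$, the energy $\mathcal E_\zeta$ is the right-hand side of \eqref{planar} with parameter $\ep_\zeta$ and
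\[
w=(1-\vartheta r^2)\frac{m^3}h=\frac{(1-\vartheta r^2)\,m^4}{\sqrt{m^2+\zeta^2r^2}},\qquad q=\frac{m^2r^2}{t^2}\,w .
\]
The form $Jv_\zeta\,dy$ is invariant under this change of variables. We take $\phi=m^4(m-\delta)_+/(1-\delta)$.

The functions $w,q,\phi$ equal $1$ at the origin. They are uniformly Lipschitz in $r$, and hence in $t$. They satisfy $w\ge cm^4$ and $q\ge cm^6$, and $\phi$ vanishes where $T-t\le c\delta^2$. The assumption on $\beta$ enters in the comparison of $\phi$ with $w$. Let $\kappa=\min(1,2-\beta^{-2})>0$. Since $\zeta^2-1\le1-\kappa$,
\begin{equation}\label{key}
\Big(\frac{m^5}{m^3/h}\Big)^2=(1-r^2)\big(1+(\zeta^2-1)r^2\big)\le1-\kappa r^2 .
\end{equation}
As $\phi\le m^5$, it follows that $\phi\le w(1-\kappa r^2/4)$ for small $\ep$. Thus the hypotheses of Proposition~\ref{prop:planar} hold with a constant $A$ that depends only on $\beta$.

Because $w\,dt/t=(1-\vartheta r^2)m^3\,dr/r$ and $t/r\to1$ at the origin,
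\[
W=\int_0^1\frac{m^3-1}r\,dr+O(\vartheta)=\log2-\frac43+O(\vartheta).
\]
We apply Proposition~\ref{prop:planar} with $\tau/2$. We control the cutoff by $0\le m^5-\phi\le C\delta w$ and the pointwise bound on the Jacobian. The result is
\begin{equation}\label{leaf}
\Lambda(\zeta)\,\mathcal J(\zeta)\le(1+C\delta L)\,\mathcal E_\zeta,
\end{equation}
where
\[
\Lambda(\zeta)=L+\frac12\log\Big(\sigma+\frac\delta4\Big)+\log2-\frac43+\frac\gamma\pi-\tau .
\]

\step{3}{Averaging over the leaves}
Let $\bar\Lambda=\int\sigma\Lambda\,d\zeta\big/\int\sigma\,d\zeta$. By \eqref{integrals},
\[
\bar\Lambda=L+\Lambda_0-\tau+o(1).
\]
Define $\chi(\zeta)=\int_{-1/\beta}^\zeta\sigma(\bar\Lambda-\Lambda)$. Then $\chi(\pm1/\beta)=0$ and $|\chi'|\le C$, so $|\chi|\le C\sigma$. By \eqref{Qslices},
\begin{equation}\label{two}
\frac52\,\bar\Lambda\,Q(v)=\int\sigma\Lambda\,\mathcal J\,d\zeta+\int\chi'\mathcal J\,d\zeta .
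\end{equation}

We now regard $\zeta=z/m$ as a function on $D$. It satisfies $|\nabla\zeta|\le C/m^2$ and $Jv_\zeta\,dy\,d\zeta=\nabla\zeta\cdot Jv\,dx$. The function $\chi(\zeta)m^5$, extended by zero outside $D$, is Lipschitz, so its gradient is orthogonal to $Jv$. Therefore
\[
\int\chi'\mathcal J\,d\zeta=\int_Dm^5\,\nabla\big(\chi(\zeta)\big)\cdot Jv=\int_DY\cdot Jv,\qquad Y=5\chi(\zeta)\,m^3\,(x_1,x_2,0).
\]
Extended by zero, $Y$ has Lipschitz constant at most $C$, and $|Y|\le Cr\rho$. Proposition~\ref{prop:jac} and Young's inequality yield
\begin{equation}\label{gauge}
\int\chi'\mathcal J\,d\zeta\le\int_{D_+}\Big(\frac{Cr}L+C\delta\Big)g(v)\le\int_{D_+}\big(\vartheta r^2+CL^{-3/2}\big)g(v).
\end{equation}

\step{4}{Conclusion}
We bound the first term in \eqref{two} by \eqref{leaf} and \eqref{Gslices}, and the second by \eqref{gauge}. This gives
\[
\frac52\,\bar\Lambda\,Q(v)\le(1+CL^{-3/2})\,G(v).
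\]
By Proposition~\ref{prop:red}(ii), $\Omega_\ep\ge\frac52(L+\Lambda_0-\tau)-o(1)$. Since $\tau>0$ is arbitrary, the proof is complete.
\end{proof}

\section{Elongated traps}\label{sec:cigar}

\begin{proof}[Proof of Theorem~\ref{thm3}]
\step{1}{The axis is not optimal}
We use the second variation of the line energy from \cite{AJ}, with a different test function. Let $\Gamma_s$ be the curve $t\mapsto(sf(t),0,t/\beta)$, $|t|\le1$. Its endpoints lie outside $D$, and along it $\rho=(1-t^2-s^2f^2)_+$. For smooth even $f$, an expansion in $s$ gives
\[
\beta\int_{\Gamma_s}\Big(\rho\,ds-\frac54\rho^2dz\Big)=s^2\int_0^1\big[\beta^2(1-t^2)f'^2+(3-5t^2)f^2\big]dt+O(s^4).
\]
For $f=1+12t^4$ and $\beta\le1/2$, the integral on the right is at most
\[
\frac{128}7+\frac43-\frac{96}{35}-\frac{192}{11}=-\frac{668}{1155}<0 .
\]
Hence $\RR>4/5$, and $\lim\Omega_\ep/L=2/\RR<5/2$ by Theorem~\ref{thm1}.

\step{2}{Symmetry breaking}
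Let $\Omega_\ep<\Omega\le(\frac52-\tau)L$, and suppose that a minimizer $u=\eta v$ satisfies $\partial_\theta u=inu$. Then $F(v)<\Omega P(v)=\Omega nM$, so $n\ge1$.

By \eqref{red} and the Cauchy--Schwarz inequality, $P(v)\le C\sqrt{F(v)}+C\delta F(v)$. Hence $F(v)\le CL^2$, and so $|\tilde v|^2\to1$ in $L^2(D)$. Using \eqref{integrals},
\[
\int\rho\,J_3\tilde v=\int_D(i\tilde v,\partial_\theta\tilde v)=n\int_D|\tilde v|^2=n\Big(\frac52M+o(1)\Big).
\]
On the other hand, Proposition~\ref{prop:jac} with $Y=\rho\,\mathbf e_z$ bounds the left-hand side by
\[
(1+o(1))\frac{F(v)}L\le(1+o(1))\Big(\frac52-\tau\Big)nM .
\]
This is impossible for small $\ep$.
\end{proof}

\begin{thebibliography}{BJOS13}
\bibitem[Aft06]{Aft} A. Aftalion, \emph{Vortices in Bose--Einstein Condensates}, Birkh\"auser, Boston, 2006.
\bibitem[AJ02]{AJ} A. Aftalion and R. L. Jerrard, \emph{Shape of vortices for a rotating Bose--Einstein condensate}, Phys. Rev. A 66 (2002), 023611.
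\bibitem[AJR11]{AJR} A. Aftalion, R. L. Jerrard, and J. Royo-Letelier, \emph{Non-existence of vortices in the small density region of a condensate}, J. Funct. Anal. 260 (2011), 2387--2406.
\bibitem[AR01]{AR} A. Aftalion and T. Rivi\`ere, \emph{Vortex energy and vortex bending for a rotating Bose--Einstein condensate}, Phys. Rev. A 64 (2001), 043611.
\bibitem[AP14]{AP} R. Alicandro and M. Ponsiglione, \emph{Ginzburg--Landau functionals and renormalized energy: a revised $\Gamma$-convergence approach}, J. Funct. Anal. 266 (2014), 4890--4907.
\bibitem[BJOS13]{BJOS} S. Baldo, R. L. Jerrard, G. Orlandi, and H. M. Soner, \emph{Vortex density models for superconductivity and superfluidity}, Comm. Math. Phys. 318 (2013), 131--171.
\bibitem[BBH94]{BBH} F. Bethuel, H. Brezis, and F. H\'elein, \emph{Ginzburg--Landau Vortices}, Birkh\"auser, Boston, 1994.
\bibitem[DGPS99]{DGPS} F. Dalfovo, S. Giorgini, L. P. Pitaevskii, and S. Stringari, \emph{Theory of Bose--Einstein condensation in trapped gases}, Rev. Mod. Phys. 71 (1999), 463--512.
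\bibitem[Fet09]{Fet} A. L. Fetter, \emph{Rotating trapped Bose--Einstein condensates}, Rev. Mod. Phys. 81 (2009), 647--691.
\bibitem[IM06a]{IM1} R. Ignat and V. Millot, \emph{The critical velocity for vortex existence in a two-dimensional rotating Bose--Einstein condensate}, J. Funct. Anal. 233 (2006), 260--306.
\bibitem[IM06b]{IM2} R. Ignat and V. Millot, \emph{Energy expansion and vortex location for a two-dimensional rotating Bose--Einstein condensate}, Rev. Math. Phys. 18 (2006), 119--162.
\bibitem[Jer99]{Jer99} R. L. Jerrard, \emph{Lower bounds for generalized Ginzburg--Landau functionals}, SIAM J. Math. Anal. 30 (1999), 721--746.
\bibitem[Jer07]{Jer07} R. L. Jerrard, \emph{Local minimizers with vortex filaments for a Gross--Pitaevsky functional}, ESAIM Control Optim. Calc. Var. 13 (2007), 35--71.
\bibitem[LM99]{LM} L. Lassoued and P. Mironescu, \emph{Ginzburg--Landau type energy with discontinuous constraint}, J. Anal. Math. 77 (1999), 1--26.
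\bibitem[LSY00]{LSY} E. H. Lieb, R. Seiringer, and J. Yngvason, \emph{Bosons in a trap: a rigorous derivation of the Gross--Pitaevskii energy functional}, Phys. Rev. A 61 (2000), 043602.
\bibitem[LPS97]{LPS} E. Lundh, C. J. Pethick, and H. Smith, \emph{Zero-temperature properties of a trapped Bose-condensed gas: beyond the Thomas--Fermi approximation}, Phys. Rev. A 55 (1997), 2126--2131.
\bibitem[Mon08]{Mon} J. A. Montero, \emph{Hodge decomposition with degenerate weights and the Gross--Pitaevskii energy}, J. Funct. Anal. 254 (2008), 1926--1973.
\bibitem[Rom25]{Rom} C. Rom\'an, \emph{First critical field in the pinned three-dimensional Ginzburg--Landau model: a matching upper bound}, arXiv preprint (2025), to appear in Ann. Henri Poincar\'e.
\bibitem[RSS23]{RSS} C. Rom\'an, E. Sandier, and S. Serfaty, \emph{Bounded vorticity for the 3D Ginzburg--Landau model and an isoflux problem}, Proc. Lond. Math. Soc. 126 (2023), 1015--1062.
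\bibitem[San98]{San} E. Sandier, \emph{Lower bounds for the energy of unit vector fields and applications}, J. Funct. Anal. 152 (1998), 379--403.
\bibitem[SS07]{SS} E. Sandier and S. Serfaty, \emph{Vortices in the Magnetic Ginzburg--Landau Model}, Birkh\"auser, Boston, 2007.
\bibitem[Ser01]{Ser} S. Serfaty, \emph{On a model of rotating superfluids}, ESAIM Control Optim. Calc. Var. 6 (2001), 201--238.
\end{thebibliography}

\end{document}
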